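\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Fl{\F_\ell}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\q{\mathfrak{q}}
\def\fQ{\mathfrak{Q}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\bmu{\boldsymbol{\mu}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\Sel{\mathrm{Sel}}
\def\Res{\mathrm{Res}}
\def\loc{\mathrm{loc}}
\def\ab{\mathrm{ab}}

\title{Locally algebraically closed fields that are not large}
\author{Claude}
\date{Autonomous unpublished manuscript}

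\begin{document}

\begin{abstract}
Mazur and Rubin showed that an algebraic extension of $\Q$ can have degree divisible by every integer without being large. We construct Galois extensions $K/\Q$, all of whose completions are algebraically closed, such that neither $K$ nor any finite extension of $K$ is large. We also write $\Q^\ab$ as the compositum of two fields that are not large, each with the same completions as $\Q^\ab$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
A field $K$ is {\em large} (or {\em ample}) if no smooth curve over $K$ has a finite, non-empty set of $K$-points. By \cite[Proposition 1.1]{pop}, this holds exactly when $V(K)$ is Zariski dense in every irreducible $K$-variety $V$ that has a smooth $K$-point. A field $K\subset\bar\Q$ is {\em big} if its supernatural degree over $\Q$ is $\prod_p p^\infty$.
\end{defn}

Mazur and Rubin \cite{big} proved that there are uncountably many big fields that are not large. Their fields are towers of cyclic extensions which, by design, are not Galois over $\Q$. The fields whose largeness matters most, such as $\Q^\ab$ and the maximal solvable extension $\Q^{\mathrm{solv}}$ (see \cite{BF}), are Galois, and they are big at every prime and not only globally. The strongest possible condition of this local kind is the following.

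\begin{defn}
A Galois extension $K/\Q$ is {\em locally algebraically closed} if $K\Q_v=\bar\Q_v$ for every place $v$ of $\Q$.
\end{defn}

Such a field is big, since $\Gal(K/\Q)$ contains the absolute Galois group of every $\Q_p$. We show that even this does not force largeness.

\begin{thm}
\label{main}
There are uncountably many locally algebraically closed Galois extensions $K/\Q$ such that neither $K$ nor any finite extension of $K$ is large.
\end{thm}

In fact, given any elliptic curve $E/\Q$, we find such fields inside $\Q^{\mathrm{solv}}$ together with a twist $A/\Q$ of $E^4$ such that $A(K)=0$. Theorem \ref{precise} gives the full statement, over any number field. The assertion about finite extensions needs proof, since a field that is not large can have a large finite extension \cite{srin}. The same method gives the following.

\begin{thm}
\label{mainab}
There are fields $K_1$, $K_2$, neither of them large, such that $K_1K_2=\Q^\ab$ and $K_1\Q_v=K_2\Q_v=\Q_v^\ab$ for every place $v$.
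\end{thm}

The closest work since \cite{big} is that of Fischer and Nordentoft \cite{FN}, based on the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}. For suitable $E/\Q$ they realize every finite abelian group by an extension $F/\Q$ with $E(F)$ finite. Their construction is recursive, and we regard the bare existence of big abelian fields that are not large as implicit in it. For rank stability in certain nonabelian extensions see \cite{PR}.

To keep a tower Galois one must adjoin, along with a character $\psi$ of $G_F$, all of its conjugates. One must therefore control the twists by all the characters $\alpha\psi$ at once, for $\alpha$ in the group ring of $\Gal(F/\Q)$. Theorem \ref{vanish}, which does this, is the main new ingredient. We take from \cite{ds,big} the use of silent primes, and the use of two ramified primes to pass from ranks to points. As in \cite{KN}, we interpolate twists over a group ring. The idea of comparing twists at the vertices of a cube, and controlling a high-order difference by the Chebotarev theorem, is due to Smith \cite{smith}.

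\section{Characters and polynomial maps}

Throughout, $k$ is a number field, $G_F:=\Gal(\bar\Q/F)$, and $[\sigma,\tau]:=\sigma\tau\sigma^{-1}\tau^{-1}$. Characters and cochains are continuous. In this section and the next, fix a prime $\ell$, an integer $n\ge1$, and a finite Galois extension $F/k$ with group $G$. The rule $(g\Psi)(\sigma):=\Psi(g^{-1}\sigma g)$ makes $\Hom(G_F,\Z/\ell^n)$ a $(\Z/\ell^n)[G]$-module.

\begin{defn}
If $S$ is a set of places of $k$, a character of $G_F$ is {\em $S$-split} if it is trivial on the decomposition groups at all places above $S$.
\end{defn}

\begin{lem}
\label{cft}
For every finite set $S$ of places of $k$ there is a finite abelian $\ell$-extension $N_S$ of $F(\bmu_{\ell^n})$, Galois over $k$, with the following property. For all but finitely many primes $\q$ of $F$ that split completely in $N_S$, there is an $S$-split character $\Psi_\q:G_F\to\Z/\ell^n$ that is unramified outside $\q$ and surjective on the inertia group at $\q$.
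\end{lem}

\begin{proof}
Enlarge $S$ so that it contains the places dividing $\ell\infty$ and the ring $\cO_{F,S}$ of $S$-integers of $F$ is principal. Let $N_S$ be generated over $F$ by all $\ell^n$-th roots of elements of $\cO_{F,S}^\times$. If $\q$ is not above $S$, class field theory identifies the $S$-split characters unramified outside $\q$ with the characters of $\cO_{F_\q}^\times$ that kill $\cO_{F,S}^\times$. If $\q$ splits completely in $N_S$, then $\cO_{F_\q}^\times/(\cO_{F_\q}^\times)^{\ell^n}\cong\Z/\ell^n$, and $\cO_{F,S}^\times$ has trivial image in this group.
\end{proof}

If $f:\cX\to Z$ is any function between abelian groups, put $\partial_\psi f(\eta):=f(\eta+\psi)-f(\eta)$. We say that $f$ has {\em degree less than $d$} if $\partial_{\psi_1}\cdots\partial_{\psi_d}f=0$ for all $\psi_1,\dots,\psi_d$. Given elements $\psi_t$ and a finite set $I$ of indices, write $\psi_I:=\sum_{t\in I}\psi_t$ and $\partial_I:=\prod_{t\in I}\partial_{\psi_t}$. The next lemma is a form of the Chevalley--Warning theorem (compare \cite{schanuel}).

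\begin{lem}
\label{cw}
Suppose $Z$ is a finite abelian $\ell$-group and $f:\cX\to Z$ has degree less than $d$. There is a constant $C=C(Z,d)$ with the following property. If $D\ge0$, $s>C(D+1)^{d-1}$, and $\psi_1,\dots,\psi_D,\eta_1,\dots,\eta_s\in\cX$, then there is a non-empty $J\subset\{1,\dots,s\}$ such that
$$
f(\psi_I+\eta_J)=f(\psi_I)\quad\text{for every $I\subset\{1,\dots,D\}$.}
$$
\end{lem}

\begin{proof}
Every function $h$ of degree less than $d$ satisfies Newton's formula
$$
h(\eta+\psi_I)=\sum_{I'\subset I,\ |I'|<d}\partial_{I'}h(\eta).
$$
Taking $h=\partial_{\eta_J}f$ shows that it is enough to treat the sets $I$ with $|I|<d$. There are at most $(D+1)^{d-1}$ of these. Embed $Z$ in $(\Z/\ell^b)^a$. By Newton's formula for the $\eta_t$, our conditions become at most $a(D+1)^{d-1}$ congruences $P\equiv0\pmod{\ell^b}$ on the indicator vector of $J$. Each $P$ is an integer polynomial in $s$ variables, of degree less than $d$, with no constant term.

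The product $\prod_P\binom{P-1}{\ell^b-1}$ is congruent modulo $\ell$ to $1$ at the solutions and to $0$ at the other points of $\{0,1\}^s$. If $C=ad\ell^b$ its degree is less than $s$, so its sum over $\{0,1\}^s$ with signs $(-1)^{|J|}$ is zero. Hence $J=\emptyset$ is not the only solution.
\end{proof}

\section{Selmer groups}

Let $\Phi$ be a finite extension of $\Q_\ell$ containing a primitive $\ell$-th root of unity $\zeta$, with ring of integers $\cO$ and residue field $\F$. Put $\lambda:=\zeta-1$ and $\cO_m:=\cO/\lambda^m\cO$.

Suppose $0\ne\alpha=\sum\alpha_gg\in\Fl[G]$. Let $H:=\{h\in G:h\alpha=\alpha\}$ and $k_\alpha:=F^H$, and write $\alpha=(\sum_{h\in H}h)\alpha'$. For $\psi\in\Hom(G_F,\Fl)$ define
$$
\psi^\alpha:=\mathrm{cor}_{F/k_\alpha}(\alpha'\psi)\in\Hom(G_{k_\alpha},\Fl).
$$
This is independent of the choice of $\alpha'$, is additive in $\psi$, and restricts to $\alpha\psi$ on $G_F$. If $\psi$ is trivial (resp.\ unramified) at all places above a given place of $k$, then so is $\psi^\alpha$.

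Fix a finite set $\cV$ of pairs $(\alpha,V)$, where $V$ is an irreducible representation of $G_{k_\alpha}$ over $\Phi$, unramified almost everywhere and de Rham above $\ell$. Write
$$
V^*:=\Hom(V,\Phi(1)),\qquad V_\psi:=V\otimes\zeta^{\psi^\alpha},
$$
and use the same notation for lattices. We write $H^1_f$ for the local conditions and Selmer groups of Bloch and Kato \cite{BK}.

\begin{defn}
An {\em $\ell'$-element} of $G_k$ is one that topologically generates a group of order prime to $\ell$. An element $\phi\in G_{F(\bmu_\ell)}$ is {\em silent} if no $G_k$-conjugate of $\phi$ has an eigenvalue, on any $V$ occurring in $\cV$, that reduces to $1\in\bar\F$.
\end{defn}

We assume that there is a finite Galois extension $N/k$ containing $F(\bmu_{\ell^n})$ such that:
\begin{itemize}
\item[(H1)]
for each $(\alpha,V)\in\cV$ there is an $\ell'$-element $\gamma_V\in G_N$, all of whose $G_k$-conjugates act on $V$ as the same scalar $c_V\ne\pm1$;
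\item[(H2)]
there is an $\ell'$-element $\gamma_0\in G_N$ such that every element of $G_N$ that agrees with $\gamma_0$ on $k^\ab$ is silent.
\end{itemize}
Note that an $\ell'$-element of $G_N$ fixes every pro-$\ell$ extension of $N$. In particular it fixes $\bmu_{\ell^\infty}$ and the fields of Lemma \ref{cft}.

Let $S$ be a finite set of places of $k$ containing those that divide $\ell\infty$ and those above which $N$ or some $V$ ramifies. A prime outside $S$, or a place above it, is {\em silent} if its Frobenius elements in $G_k$ are silent. Let $\cX(S)\subset\Hom(G_F,\Fl)$ be the space of reductions modulo $\ell$ of those $S$-split characters $G_F\to\Z/\ell^n$ that ramify only at silent primes.

\begin{thm}
\label{vanish}
There is a $\psi\in\cX(S)$ such that for every $(\alpha,V)\in\cV$, at least one of $H^1_f(k_\alpha,V_\psi)$ and $H^1_f(k_\alpha,(V_\psi)^*)$ is zero.
\end{thm}

The proof takes up the rest of this section. Put $r_V(\psi):=\dim H^1_f(k_\alpha,V_\psi)$, and choose $\psi_0\in\cX(S)$ minimizing $\sum_\cV r_V(\psi_0)$. Replace each $V$ by $V_{\psi_0}$ and enlarge $S$ accordingly. This does not affect (H1), (H2), or the set of silent elements. Thus we may assume that
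\begin{equation}
\label{min}
\textstyle\sum_\cV r_V(\psi)\ge\sum_\cV r_V(0)\quad\text{for every $\psi\in\cX(S)$.}
\end{equation}
We will show that $\psi=0$ now satisfies the theorem. Suppose not, and fix a {\em distinguished} pair for which $H^1_f(k_\alpha,V)$ and $H^1_f(k_\alpha,V^*)$ are both nonzero.

\subsection*{Lattices and auxiliary primes}
For any pair $(\alpha,V)\in\cV$ we abbreviate $k':=k_\alpha$, $\gamma:=\gamma_V$, $c:=c_V$. Since $c$ is a root of unity of order prime to $\ell$, we have $c^2-1\in\cO^\times$. The element $\gamma$ acts on $V^*$ as $c^{-1}$. An $\cO[G_{k'}]$-module on which $\gamma$ acts as $c^{\pm1}$ has no nonzero invariants, and every class in its $H^1$ contains a cocycle $u$ with $u(\gamma)=0$. Such a cocycle satisfies
\begin{equation}
\label{sah}
u([\gamma,\sigma])=(c^{\pm1}-1)u(\sigma)\quad\text{for every $\sigma\in G_{k'}$.}
\end{equation}

We choose a $G_{k'}$-stable lattice $T$ in each $V$, arbitrarily except for the distinguished pair. For that pair, take cocycles $x$ and $y$ vanishing at $\gamma$ and representing nonzero classes in $H^1_f(k',V)$ and $H^1_f(k',V^*)$. Let $T$ be the $\cO$-span of the values of $x$. It is bounded, nonzero and $G_{k'}$-stable, so it is a lattice because $V$ is irreducible. Scale $y$ so that its values lie in $T^*$ and are not all zero in $T^*\otimes\F$. Writing $(\,,)$ for the pairing $T\times T^*\to\cO(1)$, we can then fix $\sigma_0,\tau_0\in G_{k'}$ such that
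\begin{equation}
\label{unit}
(x(\sigma_0),y(\tau_0))\ \text{generates $\cO(1)$.}
\end{equation}

Return to an arbitrary pair, and put $T_m:=T/\lambda^mT$. Let $H^1_f(k'_v,T)$ be the inverse image of $H^1_f(k'_v,V)$. It is orthogonal to $H^1_f(k'_v,T^*)$ under the local Tate pairing \cite[Proposition 3.8]{BK}; at archimedean places this holds because $H^2(k'_v,\cO(1))=0$. The images of these groups define a Selmer group $\Sel(T_m)\subset H^1(k',T_m)$. Since $H^0(k',V/T)=0$, the following standard facts hold with $r=\dim H^1_f(k',V)$ (see \cite[Chapter I and Appendix B]{rubin}):
\begin{itemize}
\item
$H^1_f(k',T)$ is free of rank $r$, and $H^1_f(k',T)\otimes\cO_m$ injects into $\Sel(T_m)$;
\item
$\Sel(T_m)\cong H^1_f(k',V/T)[\lambda^m]$, and $H^1_f(k',V/T)$ is the sum of $(\Phi/\cO)^r$ and a finite module.
\end{itemize}
Fix $e\ge0$ such that $\lambda^e$ kills these finite modules for all pairs in $\cV$, and put
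$$
j:=e+|G|+1.
$$

For each pair choose a finite set $Q$ of primes of $k'$, not above $S$, such that
\begin{itemize}
\item
the decomposition groups at $Q$ act trivially on $T_{2j}$ and $\bmu_{\ell^{2j}}$,
\item
no nonzero class in $H^1(k',T\otimes\F)$ or $H^1(k',T^*\otimes\F)$ is both unramified outside $S$ and trivial at all primes of $Q$.
\end{itemize}
Only finitely many classes are unramified outside $S$, and $[\gamma,\sigma]$ acts trivially on $T$ and $\bmu_{\ell^\infty}$. So $Q$ exists by \eqref{sah} and the Chebotarev theorem. The $\cO_{2j}$-modules
$$
\cH:=\bigoplus_{v\in Q}H^1(k'_v,T_{2j}),\qquad \cH^*:=\bigoplus_{v\in Q}H^1(k'_v,T^*_{2j})
$$
are free, and the local Tate pairings sum to a pairing $\langle\,,\rangle:\cH\times\cH^*\to\cO_{2j}$. Let $S_1$ consist of $S$ and the primes of $k$ below the various sets $Q$, and put $\cX:=\cX(S_1)$.

\subsection*{Families of classes}
For a finite subspace $W\subset\cX$, let $\Gamma_W:=\Hom(W,\Fl)$ and let $R_W$ be the local ring $\cO[\Gamma_W]$. Define $\Theta:G_{k'}\to\Gamma_W\subset R_W^\times$ by $\Theta(\sigma)(\psi):=\psi^\alpha(\sigma)$. If $Y$ is a finite $R_W$-module killed by $\lambda^{2j}$, we twist the action of $G_{k'}$ on $T\otimes_\cO Y$ by $\Theta$, and on $T^*\otimes_\cO Y$ by $\Theta^{-1}$.

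The character $\Theta$ is locally trivial above $S_1$ and ramifies only at silent places. At a silent place all local cohomology of $T\otimes Y$ and $T^*\otimes Y$ vanishes. Indeed, it is enough to check this for $Y=\F$, where $H^0$ and $H^2$ vanish by silence and local duality, and then $H^1$ vanishes by the Euler characteristic formula.

\begin{defn}
Let $\Sel^Q(T\otimes Y)\subset H^1(k',T\otimes Y)$ consist of the classes that are unramified outside $S$ and $Q$, and that lie in the image of $H^1_f(k'_v,T)\otimes Y$ at every $v$ above $S$. Define $\Sel^Q(T^*\otimes Y)$ in the same way.
\end{defn}

\begin{lem}
\label{relax}
The following hold for $T$, and similarly for $T^*$.
\begin{enumerate}
\item
The localization map $\loc_Q:\Sel^Q(T\otimes Y)\to\cH\otimes Y$ is injective.
\item
If $Y$ is free of rank $a$ over $\cO_m$, then $|\Sel^Q(T\otimes Y)|=|\Sel^Q(T_m)|^a$.
\item
A surjection of $R_W$-modules that are free over $\cO_m$ induces a surjection on $\Sel^Q$.
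\end{enumerate}
\end{lem}

\begin{proof}
We claim that a class in $H^1(k',T\otimes Y)$ that is unramified outside $S$ and trivial at $Q$ is zero. For $Y=\F$ this is the choice of $Q$. In general choose $Y'\subset Y$ with quotient $\F$, so that our class comes from a class in $H^1(k',T\otimes Y')$. The latter satisfies the same conditions, because the decomposition groups at $Q$, and the inertia groups at non-silent places outside $S$, act trivially on $T\otimes Y$. The claim follows by induction, and gives (i). It holds equally for $T^*$.

The Cartier dual of $T\otimes Y$ is $T^*\otimes Y^\vee$, where $Y^\vee$ is the Pontryagin dual. So by the claim, the Selmer group dual to $\Sel^Q(T\otimes Y)$ is zero. Wiles' formula \cite[Theorem 8.7.9]{NSW} therefore says that $|\Sel^Q(T\otimes Y)|$ is the product over all $v$ of the order of the local condition divided by $|H^0(k'_v,T\otimes Y)|$. The factors outside $S$ and $Q$ are $1$. At the remaining places the module and its local condition are sums of $a$ copies of those for $T_m$. This proves (ii).

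A short exact sequence of $R_W$-modules that are free over $\cO_m$ splits over $\cO_m$. After tensoring with $T$ it therefore splits locally above $S$, compatibly with the local conditions. Since the global invariants vanish, it induces a left exact sequence on $\Sel^Q$. Now (iii) follows from (ii) by counting.
\end{proof}

Suppose $m\le2j$ and $u\in\Sel^Q(T_m)$. Since $\cX$ is countable, Lemma \ref{relax}(iii) lets us choose compatible lifts $\tilde u_W\in\Sel^Q(T\otimes R_W/\lambda^m)$ for all $W$. Write $\loc_Q\tilde u_W=\sum_{h\in\Gamma_W}u_h\otimes h$, and define
$$
P_u:\cX\to\cH/\lambda^m\cH,\qquad P_u(\psi):=\sum_{h\in\Gamma_W}\zeta^{h(\psi)}u_h\quad(\psi\in W).
$$
Then $P_u(0)=\loc_Qu$. Specializing $\tilde u_W$ along $h\mapsto\zeta^{h(\psi)}$ shows that $P_u(\psi)\in\loc_Q\Sel^Q(T_{\psi,m})$. Since $\zeta^a-1\equiv a\lambda\pmod{\lambda^2}$, for $\psi,\psi_1,\dots,\psi_d\in W$ we have
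\begin{equation}
\label{diff}
\partial_{\psi_1}\cdots\partial_{\psi_d}P_u(\psi)\equiv\lambda^d\sum_hh(\psi_1)\cdots h(\psi_d)\,u_h\pmod{\lambda^{d+1}}.
\end{equation}
In particular $P_u$ has degree less than $m$. The same construction applies to $T^*$.

For the distinguished pair, taking $m=2j$ gives maps $P_x:\cX\to\cH$ and $P_y:\cX\to\cH^*$. Let $f$ be the function on $\cX$ whose components are
\begin{itemize}
\item
the maps $P_u$, for all pairs in $\cV$ and all $u\in\Sel^Q(T_j)$,
\item
the reductions of $P_x$ and $P_y$ modulo $\lambda^j$.
\end{itemize}
It takes values in a finite abelian $\ell$-group and has degree less than $j$. The next lemma turns a congruence modulo $\lambda^j$ into one of nearly twice the precision.

\begin{lem}
\label{second}
If $\psi\in\cX$ and $f(\psi)=f(0)$, then $\langle P_x(\psi),P_y(0)\rangle\equiv0\pmod{\lambda^{2j-e}}$.
\end{lem}

\begin{proof}
For every pair in $\cV$, the hypothesis shows that $\loc_Q\Sel^Q(T_{\psi,j})$ contains $\loc_Q\Sel^Q(T_j)$. By Lemma \ref{relax}(i,ii) these groups are equal. Passing to the classes unramified at $Q$, we see that $\loc_Q$ identifies $\Sel(T_{\psi,j})$ with $\Sel(T_j)$. This gives an inclusion
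$$
\cO_{j-e}^{\,r_V(\psi)}\cong\lambda^e\bigl(H^1_f(k',T_\psi)\otimes\cO_j\bigr)\subset\lambda^e\Sel(T_j)\cong\cO_{j-e}^{\,r_V(0)}.
$$
Hence $r_V(\psi)\le r_V(0)$ for every pair, and by \eqref{min} all these inclusions are equalities.

For the distinguished pair, it follows that there is a $\xi\in\loc_QH^1_f(k',T_\psi)\subset\cH$ with $\xi\equiv P_x(0)\pmod{\lambda^{j-e}}$. We have $\langle\xi,P_y(0)\rangle=0$ because both entries are unramified. Global reciprocity gives $\langle\xi,P_y(\psi)\rangle=\langle P_x(\psi),P_y(\psi)\rangle=0$, because the local pairings outside $Q$ vanish. Therefore
$$
\langle P_x(\psi),P_y(0)\rangle=\langle P_x(\psi)-\xi,\;P_y(0)-P_y(\psi)\rangle.
$$
The entries on the right are divisible by $\lambda^{j-e}$ and $\lambda^j$, respectively.
\end{proof}

\subsection*{A cube of twists}
From now on all notation refers to the distinguished pair. Fix an integer $D\ge2(j+|G|)$. By (H2), infinitely many silent primes of $k$ split completely in $N_{S_1}$. For almost all of them, Lemma \ref{cft} gives an element of $\cX$ ramified at exactly one prime of $F$, lying above the given prime. Apply Lemma \ref{cw} $D$ times to the function $(f,P_x,P_y)$, each time taking for the $\eta_t$ such elements attached to distinct primes of $k$ not used before. We obtain $\psi_1,\dots,\psi_D\in\cX$ such that:
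\begin{itemize}
\item[(a)]
$f$, $P_x$ and $P_y$ are constant on $\{\psi_I:I\subset\{1,\dots,D\}\}$;
\item[(b)]
for each $t$ there is a silent prime $q_t$ of $k$ such that $\psi_t$ ramifies at exactly one prime above $q_t$, and the other $\psi_{t'}$ are unramified above $q_t$.
\end{itemize}

Let $\cR$ be the quotient of $\F[X_1,\dots,X_D]$ by all the $X_t^2$ and all monomials of degree $j+|G|$. The monomials $X_I:=\prod_{t\in I}X_t$ with $|I|<j+|G|$ form a basis. If $W$ contains the $\psi_t$, map $R_W$ to $\cR$ by $h\mapsto\prod_t(1+h(\psi_t)X_t)$. Fix cocycles $\bx$ and $\by$ representing the images of $\tilde x_W$ and $\tilde y_W$ in $\Sel^Q(T\otimes\cR)$ and $\Sel^Q(T^*\otimes\cR)$. By (a) and \eqref{diff},
\begin{equation}
\label{const}
\loc_Q\bx=P_x(0)\otimes1,\qquad\loc_Q\by=P_y(0)\otimes1.
\end{equation}

Now let $\psi\in\cX$, and take $W$ to contain $\psi$ also. Map $R_W$ to $\cR[\epsilon]/(\epsilon^2)$ by
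$$
h\mapsto(1+h(\psi)\epsilon)\prod_t(1+h(\psi_t)X_t).
$$
The image of $\tilde x_W$ is represented by a cocycle of the form $\bx+\epsilon\bx'$. Define
$$
\beta(\psi):=\langle\loc_Q\bx',\loc_Q\by\rangle
=\sum_IX_I\sum_{h\in\Gamma_W}\langle x_h,P_y(0)\rangle\,h(\psi)\prod_{t\in I}h(\psi_t).
$$
The second expression shows that $\beta:\cX\to\cR$ is additive.

\begin{prop}
\label{upper}
There is a constant $C$, independent of $D$, such that
$$
\dim_{\Fl}\beta(\cX)\le C(D+1)^{j-1}.
$$
\end{prop}

\begin{proof}
Let $C$ be the constant of Lemma \ref{cw} for $f$. Suppose $\eta_1,\dots,\eta_s\in\cX$ have linearly independent images under $\beta$, with $s>C(D+1)^{j-1}$. By Lemma \ref{cw} and (a), some non-empty sum $\psi=\eta_J$ satisfies $f(\psi_I+\psi)=f(\psi_I)=f(0)$ for all $I$. By Lemma \ref{second},
$$
\langle\partial_I\partial_\psi P_x(0),P_y(0)\rangle\equiv0\pmod{\lambda^{2j-e}}\quad\text{for all $I$.}
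$$
If $|I|<j+|G|$ then $|I|+2\le2j-e$, so \eqref{diff} shows that the coefficient of $X_I$ in $\beta(\psi)$ is zero. Thus $\beta(\eta_J)=0$, a contradiction.
\end{proof}

\begin{prop}
\label{lower}
The $\F$-span $\mathcal B$ of $\beta(\cX)$ has dimension at least $\binom Dj$.
\end{prop}

\begin{proof}
Fix a generator of $\bmu_\ell$, and use it to identify the groups $\bmu_\ell=\Fl$ and $\cR(1)=\cR$. Let $\Delta\subset G_k$ be a set of representatives for $G_{k'}\backslash G_k$. For $g\in\Delta$ put $a_g:=\alpha_g\,\mathrm{cyc}(g)^{-1}$, where $\mathrm{cyc}$ is the mod $\ell$ cyclotomic character. The $a_g$ are not all zero.

\smallskip
{\em Step 1: a formula for $\beta$.}
By \eqref{const}, $\bx$ and $\by$ are unramified at $Q$. Hence the class of $\bx\cup\by$ in $H^2(k',\cR(1))=\mathrm{Br}(k')[\ell]\otimes\cR$ is locally trivial everywhere, and so it is zero. Write $\bx\cup\by=dz$. For a silent element $\phi$ define
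$$
\omega(\phi):=z(\phi)+\bigl(\bx(\phi),\,\phi(\phi-1)^{-1}\by(\phi)\bigr)\in\cR.
$$
Choose a finite set $S_2\supset S_1$ such that $\bx$, $\by$, $z$ and the actions on their coefficient modules factor through a finite Galois extension of $k$ unramified outside $S_2$. We claim that
\begin{equation}
\label{formula}
\sum_{g\in\Delta}a_g\,\omega(g\phi g^{-1})\in\beta(\cX)\quad\text{for every silent $\phi$ that fixes $N_{S_2}$.}
\end{equation}

Choose a place $\fQ$ of $\bar\Q$, above a prime $q\notin S_2$ of $k$ of large norm, whose Frobenius agrees with $\phi$ on a sufficiently large finite Galois extension of $k$. Then $q$ is silent and splits completely in $N_{S_2}$. Lemma \ref{cft} gives $\psi\in\cX(S_2)$ ramified only at the prime of $F$ below $\fQ$. Scale $\psi$ so that on the inertia group of $\fQ$ it is the tame character with values in $\bmu_\ell$. Put $\theta:=\psi^\alpha$. The places of $k'$ above $q$ are those below the $g\fQ$ with $g\in\Delta$, and on the inertia group of $g\fQ$ the character $\theta$ is $a_g$ times the tame character.

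The cocycle condition on $\bx+\epsilon\bx'$ says that $d\bx'=-\theta\cup\bx$. Thus
$$
w:=\bx'\cup\by-\theta\cup z
$$
is a $2$-cocycle with values in $\cR(1)$, and its local invariants sum to zero. Above $S_2$ the character $\theta$ is locally trivial, so locally $w$ is the cup product of the cocycles $\bx'$ and $\by$. The places in $Q$ therefore contribute $\beta(\psi)$. The other places above $S_2$ contribute zero, because the local conditions there are orthogonal. At places above neither $S_2$ nor $q$, all the cochains are unramified, so these also contribute zero.

At the place below $g\fQ$, silence lets us write $\by=dy_0$ locally, with $y_0\in T^*\otimes\cR$. Then
$$
w+d(\bx'\cup y_0)=-\theta\cup(z+\bx\cup y_0).
$$
Here $z+\bx\cup y_0$ is an unramified $1$-cocycle whose value at Frobenius is $\omega(g\phi g^{-1})$. By the formula for the tame symbol the local invariant is $\pm a_g\,\omega(g\phi g^{-1})$, with a sign that depends only on conventions. This proves \eqref{formula}.

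\smallskip
{\em Step 2: commutators.}
Let $U$ be the group of elements of $G_N$ all of whose $G_k$-conjugates act trivially on $T\otimes\cR$ and $T^*\otimes\cR$. It is normal in $G_k$, and by (H1) it contains $[\gamma,\sigma]$ for every $\sigma\in G_k$. The cocycles $\bx$ and $\by$ restrict to $G_{k'}$-equivariant homomorphisms on $U$. For $\sigma,\tau\in U$ put
$$
b(\sigma,\tau):=\sum_{g\in\Delta}a_g\bigl(\bx(g\sigma g^{-1}),\by(g\tau g^{-1})\bigr).
$$
We claim that $b(\sigma,\tau)\in\mathcal B$.

Let $\kappa:=[\sigma,\tau]$. Then $\bx(\kappa)=\by(\kappa)=0$, and $dz=\bx\cup\by$ gives
$$
z(\kappa)=(\bx(\tau),\by(\sigma))-(\bx(\sigma),\by(\tau)),\qquad\omega(\kappa\phi)=z(\kappa)+\omega(\phi).
$$
The same holds for the conjugates of $\sigma$ and $\tau$. Both $\gamma_0$ and $\kappa\gamma_0$ are silent by (H2). Both fix $N_{S_2}$, which is an abelian $\ell$-extension of $F(\bmu_{\ell^n})$. Subtracting these two instances of \eqref{formula} gives
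$$
b(\sigma,\tau)-b(\tau,\sigma)\in\mathcal B.
$$
Replacing $\sigma$ by $\gamma\sigma\gamma^{-1}$ gives $c\,b(\sigma,\tau)-c^{-1}b(\tau,\sigma)\in\mathcal B$. Since $c\ne c^{-1}$ in $\F$, the claim follows.

\smallskip
{\em Step 3: separating the conjugates.}
Fix $g_0\in\Delta$ with $a_{g_0}\ne0$, and put
$$
\sigma:=g_0^{-1}[\gamma,\sigma_0]g_0,\quad\tau:=g_0^{-1}[\gamma,\tau_0]g_0,\quad
b_g:=a_g\bigl(\bx(g\sigma g^{-1}),\by(g\tau g^{-1})\bigr).
$$
By \eqref{sah} and \eqref{unit}, $b_{g_0}$ is a unit of the local ring $\cR$.

By the definition of $k'$, the vectors $g^{-1}\alpha\in\Fl[G]$, for $g\in\Delta$, are distinct and nonzero. So some polynomial on $\Fl[G]$ is nonzero at $g_0^{-1}\alpha$ and zero at the other $g^{-1}\alpha$, and we can take it to be the $j$-th power of a linear form times $|\Delta|-1$ affine linear functions. Expanding this product, we find an integer $i$ with $j\le i<j+|G|$ and linear forms $\nu_1,\dots,\nu_i$ on $\Fl[G]$ such that
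$$
u:=\sum_{g\in\Delta}b_g\,\nu_1(g^{-1}\alpha)\cdots\nu_i(g^{-1}\alpha)\in\cR^\times.
$$

Let $I=\{t_1,\dots,t_i\}$ be any subset of $\{1,\dots,D\}$ of size $i$. By (b), $\alpha'\psi_t$ ramifies above $q_t$ for every nonzero $\alpha'\in\Fl[G]$. Hence the subgroup of $G_F$ generated by the inertia groups above $q_{t_s}$ contains an element $\delta_s$ such that $(\alpha'\psi_{t_s})(\delta_s)=\nu_s(\alpha')$ for all $\alpha'$. Using (b) again, $g\delta_sg^{-1}$ acts on $T\otimes\cR$ as multiplication by $1+\nu_s(g^{-1}\alpha)X_{t_s}$. So for every $\sigma'\in U$,
$$
\bx(g[\delta_s,\sigma']g^{-1})=\nu_s(g^{-1}\alpha)X_{t_s}\,\bx(g\sigma'g^{-1}).
$$
It follows that
$$
b\bigl([\delta_1,[\delta_2,\dots,[\delta_i,\sigma]\dots]],\tau\bigr)=uX_I.
$$
By Step 2, $\mathcal B$ contains the $\binom Di\ge\binom Dj$ linearly independent elements $uX_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
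If there is a distinguished pair, Propositions \ref{upper} and \ref{lower} give $\binom Dj\le C(D+1)^{j-1}$ for all large $D$, with $j$ and $C$ fixed. This is impossible.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{mainab}}

Fix a nonzero abelian variety $B$ over $k$. If $\chi$ is a character of $G_k$ of finite order, let $k_\chi$ be the cyclic extension that it cuts out. If $\chi:G_k\to\mathbb C^\times$ has order $m$, let $B_\chi$ be the twist of $B^{\varphi(m)}$ with
$$
B_\chi(\bar\Q)=B(\bar\Q)\otimes\Z[\bmu_m],
$$
where $\sigma\in G_k$ acts as $\sigma\otimes\chi(\sigma)$ (see \cite{MRS}).

\begin{defn}
\label{adm}
Let $L/k$ be a finite Galois extension. Consider a finite list of pairs $(M_i,\chi_i)$, where $M_i/k$ is a finite Galois extension and $\chi_i$ is a character of $G_k$ of order $m_i$. The list is {\em $\ell$-admissible over $L$} if
\begin{enumerate}
\item
the $m_i$ are pairwise coprime, and the prime-to-$\ell$ part of each exceeds $2$,
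\item
each $M_i/k$ is abelian or has degree prime to $m_i$,
\item
each $k_{\chi_i}\cap LM_i(B[\ell^\infty])$ has $\ell$-power degree over $k$.
\end{enumerate}
It is {\em admissible over $L$} if this holds for every prime $\ell$.
\end{defn}

\begin{prop}
\label{step}
Suppose the list $(M_i,\chi_i)$ is $\ell$-admissible over $L$. Let $F\subset L$ be Galois over $k$ with group $G$, let $S$ be a finite set of places of $k$, and let $\Psi_0\in\Hom(G_F,\Z/\ell^n)$. Then there is a $\Psi\in\Hom(G_F,\Z/\ell^n)$ such that, if $F'/F$ is the extension cut out by all the $G$-conjugates of $\Psi$:
\begin{enumerate}
\item
$\Psi-\Psi_0$ is $S$-split,
\item
there are primes $r_1,r_2\notin S$ of $k$, with different residue characteristics, such that $\rho\Psi$ ramifies above both of them for every nonzero $\rho\in(\Z/\ell^n)[G]$,
\item
$B_{\chi_i}(LM_iF')=B_{\chi_i}(LM_i)$ for every $i$,
\item
if the list is admissible over $L$, then it is admissible over $LF'$.
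\end{enumerate}
\end{prop}

\begin{proof}
Enlarge $S$ to contain the places dividing $\ell\infty$, the primes of bad reduction for $B$, and the primes above which $L$, $\Psi_0$, or some $M_i$ or $\chi_i$ ramifies. Choose $r_1,r_2\notin S$, of large and different residue characteristics, splitting completely in $N_S$. Start with $\Psi:=\Psi_0+\Psi_{\mathfrak r_1}+\Psi_{\mathfrak r_2}$, where $\mathfrak r_s$ is a prime of $F$ above $r_s$ and $\Psi_{\mathfrak r_s}$ is given by Lemma \ref{cft}. Then (i) and (ii) hold, and they continue to hold if we add an $(S\cup\{r_1,r_2\})$-split character to $\Psi$.

Let $\Phi/\Q_\ell$ be a finite extension containing the $m_i$-th roots of unity for all $i$ and a primitive $\ell^n$-th root of unity $\xi$, and put $\zeta:=\xi^{\ell^{n-1}}$. Call $\rho\in(\Z/\ell^n)[G]$ {\em good} if, for every $i$, the restriction of the character $\xi^{\rho\Psi}$ to $G_{LM_i}$ does not occur in $B_{\chi_i}(\bar\Q)\otimes\Phi$. For $t=1,\dots,n$ in turn, we will modify $\Psi$ so that every $\rho$ of additive order $\ell^t$ is good.

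Let $F_0$ be the $\ell$-extension of $F$ cut out by the conjugates of the current $\Psi$. For $0\ne\alpha\in\Fl[G]$ put $A_{\alpha,i}:=\Res_{LM_iF_0/k_\alpha}B_{\chi_i}$. Let $\cV$ consist of the pairs $(\alpha,V)$ with $V$ an irreducible constituent, for some $i$, of
\begin{equation}
\label{tate}
V_\ell(A_{\alpha,i})\otimes\Phi\cong\bigoplus_{a\in(\Z/m_i)^\times}V_\ell(B)\otimes\chi_i^a\otimes\Phi[\Gal(LM_iF_0/k_\alpha)].
\end{equation}

We check (H1) and (H2) with $N:=L(B[\ell],\bmu_{\ell^n})\subset L(B[\ell^\infty])$. Let $m_i'>2$ be the prime-to-$\ell$ part of $m_i$. By Definition \ref{adm}(iii) there is a $\gamma_i$ fixing $LM_i(B[\ell^\infty])$ such that $\chi_i(\gamma_i)$ has order $m_i'$. Passing to a component of the procyclic group that it generates, we may assume that the order of $\gamma_i$ involves only primes dividing $m_i'$. Then $\gamma_i$ also fixes $F_0$. All its conjugates act on the $a$-th summand of \eqref{tate} as $\chi_i(\gamma_i)^a$, which gives (H1).

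Let $\gamma_0$ be the prime-to-$\ell$ component of $\gamma_1\gamma_2\cdots$. Suppose $\phi\in G_N$ agrees with $\gamma_0$ on $k^\ab$, a condition that is stable under conjugation. Then $\phi$ is trivial on $B[\ell]$, and $\chi_i(\phi)=\chi_i(\gamma_i)$ has order $m_i'$. By Definition \ref{adm}(i,ii), the order of $\phi$ on $LM_iF_0$ is prime to $m_i'$. So no eigenvalue of $\phi$ on \eqref{tate} reduces to $1$, which gives (H2).

Apply Theorem \ref{vanish} with a large enough set of places containing $S\cup\{r_1,r_2\}$. We obtain a character $\psi$, which is the reduction of an $(S\cup\{r_1,r_2\})$-split character $\Psi':G_F\to\Z/\ell^n$. Replace $\Psi$ by $\Psi+\ell^{t-1}\Psi'$. This does not change $\rho\Psi$ when $\rho$ has order less than $\ell^t$.

Suppose $\rho$ has order $\ell^t$ and is not good. Write $\rho=\ell^{n-t}\rho'$, and let $\alpha\ne0$ be the reduction of $\rho'$ modulo $\ell$. On $G_{F_0}$ the new character $\xi^{\rho\Psi}$ equals $\zeta^{\alpha\psi}$. By Frobenius reciprocity, $\zeta^{\psi^\alpha}$ occurs in $A_{\alpha,i}(\bar\Q)\otimes\Phi$ for some $i$. Hence the twist of $A_{\alpha,i}\otimes\Z[\zeta]$ by $\zeta^{\psi^\alpha}$ has a $k_\alpha$-simple factor $A$ of positive rank over $k_\alpha$.

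Now $A(k_\alpha)\otimes\Q$ is a nonzero free module over the division algebra $\mathcal D:=\mathrm{End}_{k_\alpha}(A)\otimes\Q$. By Faltings \cite{faltings}, $V_\ell(A)\otimes\Phi$ is semisimple with commutant $\mathcal D\otimes\Phi$, so each irreducible summand is cut out by a nonzero idempotent of $\mathcal D\otimes\Phi$. The Kummer map
$$
A(k_\alpha)\otimes\Phi\longrightarrow H^1_f(k_\alpha,V_\ell(A)\otimes\Phi)
$$
is injective and $\mathcal D$-equivariant. Therefore every irreducible summand $V'$ has $H^1_f(k_\alpha,V')\ne0$. A polarization shows that $(V')^*$ is again a summand. But $V'\cong V\otimes\zeta^{a\psi^\alpha}$ for some $a\in\Fl^\times$ and some constituent $V$ of \eqref{tate}. This contradicts the choice of $\psi$, for the pair $(a\alpha,V)\in\cV$.

After $n$ modifications every nonzero $\rho$ is good. The characters of $\Gal(F'/F)$ are the $\xi^{\rho\Psi}$, so $B_{\chi_i}$ has the same rank over $LM_iF'$ as over $LM_i$. Moreover, (ii) implies that
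\begin{equation}
\label{disj}
F'\cap\Omega=F\quad\text{whenever $\Omega/F$ is unramified above $r_1$ or above $r_2$.}
\end{equation}
If (iii) failed, there would be a point $P\in B_{\chi_i}(LM_iF')$ not in $B_{\chi_i}(LM_i)$, and a prime $p$, with $pP\in B_{\chi_i}(LM_i)$. The field $LM_i(P)$ is unramified outside $S$ and $p$, so it equals $LM_i$ by \eqref{disj}. This contradiction proves (iii).

Finally, for any prime $p$, apply \eqref{disj} to $\Omega=LM_ik_{\chi_i}(B[p^\infty])$. It shows that $k_{\chi_i}\cap LM_i(B[p^\infty])$ is unchanged when $L$ is replaced by $LF'$. This proves (iv).
\end{proof}

\begin{lem}
\label{witness}
Suppose $L/k$ is a finite Galois extension, $m>2$, and $p$ is an odd prime not dividing $m$. There is a character $\chi$ of order $mp$ such that $B_\chi(L)=0$ and $k_\chi\cap L(B[\ell^\infty])=k$ for every $\ell$.
\end{lem}

\begin{proof}
Let $S$ be the set of primes where $L$ ramifies or $B$ has bad reduction. Choose a character $\chi'$ of order $m$ that is totally ramified at two primes outside $S$ with different residue characteristics; a suitable Dirichlet character will do. The list consisting of $(k,\chi')$ is $p$-admissible over $L$. Proposition \ref{step}, with $F=k$ and $\ell^n=p$, gives a character $\chi''$ of order $p$, also ramified at two such primes, with $B_{\chi'}(Lk_{\chi''})=B_{\chi'}(L)$.

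Put $\chi:=\chi'\chi''$. For every $\ell$, every nontrivial subextension of $k_\chi/k$ ramifies at a prime outside $S$ not dividing $\ell$. This gives the second assertion. A point of $B_\chi(L)$ lies in
$$
B_{\chi'}(Lk_{\chi''})\otimes\Z[\bmu_p]=B_{\chi'}(L)\otimes\Z[\bmu_p].
$$
It is therefore fixed by $\chi''(G_L)=\bmu_p$, so it is killed by $p$. But some element of $G_L$ acts on $B_\chi[p]$ as a primitive $m$-th root of unity, and so fixes only $0$.
\end{proof}

Let $k^{(0)}:=k$, let $k^{(d)}$ be the maximal abelian extension of $k^{(d-1)}$, and define $k_v^{(d)}$ in the same way. Fix embeddings $\bar\Q\subset\bar k_v$ over $k$, and a finite (possibly empty) set $S_0$ of places of $k$.

\begin{prop}
\label{local}
Suppose the list $(M_i,\chi_i)$ is admissible over $L$, and the places in $S_0$ split completely in $L$. Let $v\notin S_0$, let $\cL\subset k_v^{(d)}$ be a finite Galois extension of $k_v$, and let $\Omega\supset L$ be a number field. Then there is a finite Galois extension $L'/k$ with $L\subset L'\subset Lk^{(d)}$ such that:
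\begin{enumerate}
\item
$\cL\subset(L'\cap k^{(d)})k_v$,
\item
the places in $S_0$ split completely in $L'$, and $L'\cap\Omega=L$,
\item
the list is admissible over $L'$, and $B_{\chi_i}(L'M_i)=B_{\chi_i}(LM_i)$ for every $i$.
\end{enumerate}
\end{prop}

\begin{proof}
We enlarge $L$ in finitely many steps, each time replacing $\Omega$ by its compositum with the new $L$. The case $d=0$ is trivial. By induction on $d$, we may assume that $F:=L\cap k^{(d-1)}$ satisfies $Fk_v\supset\cL\cap k_v^{(d-1)}$. Then $\cL F/Fk_v$ is abelian, so it is cut out by finitely many local characters of prime power order. We treat these one at a time, keeping $F$ fixed.

By the Grunwald--Wang theorem \cite[Chapter X, Theorem 5]{AT}, local characters of finite order at finitely many places of $F$ are always the components of a global character of finite order (possibly larger than theirs). Taking a primary component, we obtain $\Psi_0:G_F\to\Z/\ell^n$ that restricts to the given local character and is $S_0$-split. Apply Proposition \ref{step} with $S$ containing $v$, $S_0$, and the primes ramified in $\Omega$, and replace $L$ by $LF'$. The field $F'$ is Galois over $k$ and lies in $k^{(d)}$, and the given local character becomes trivial over $F'k_v$. Properties (ii) and (iii) follow from Proposition \ref{step} and \eqref{disj}.
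\end{proof}

\begin{thm}
\label{precise}
Let $k$ be a number field, $B$ a nonzero abelian variety over $k$, and $S_0$ a finite set of places of $k$. There are uncountably many prosolvable Galois extensions $K/k$ such that:
\begin{enumerate}
\item
every place in $S_0$ splits completely in $K$,
\item
if $v\notin S_0$, then $(K\cap k^{(d)})k_v=k_v^{(d)}$ for every $d$, and $Kk_v=\bar k_v$,
\item
for every finite extension $K'/K$ there is a twist $A/k$ of a positive power of $B$ with $A(K')=0$. When $K'=K$, we can take $A$ to be a twist of $B^4$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K_1,K_2,\ldots$ be any sequence of infinite algebraic extensions of $k$. It is enough to construct a field $K$ as in the theorem that differs from all of them. Enumerate the finite Galois extensions of $k$ as $M_1=k,M_2,\ldots$, and enumerate the countably many triples $(v,d,\cL)$ of Proposition \ref{local}. Start with $L_0:=k$ and the empty list.

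At the $s$-th step, Lemma \ref{witness} applied to $L_{s-1}M_s$ gives a character $\chi_s$ with $B_{\chi_s}(L_{s-1}M_s)=0$. We take its order $m_s$ to be $12$ if $s=1$, and otherwise a product of two distinct primes not dividing $m_1\cdots m_{s-1}[M_s:k]$. The list $(M_i,\chi_i)_{i\le s}$ is then admissible over $L_{s-1}$. Choose $t_s\in K_s$ with $t_s\notin L_{s-1}$. Let $L_s$ be the field given by Proposition \ref{local} for the $s$-th triple, with $L=L_{s-1}$ and $\Omega=L_{s-1}(t_1,\dots,t_s)$.

Put $K:=\bigcup_sL_s$. It contains none of the $t_s$, so it differs from every $K_s$. Assertion (i) and the first part of (ii) hold by construction. The second part of (ii) follows because every finite Galois extension of $k_v$ is solvable. Finally, $B_{\chi_s}(KM_s)=0$ for every $s$, and every finite extension of $K$ lies in some $KM_s$. Since $\varphi(12)=4$, this gives (iii).
\end{proof}

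\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{precise} with $k=\Q$, $S_0=\emptyset$, and $B$ any elliptic curve. A field over which a nonzero abelian variety has only one rational point is not large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainab}]
Take $k=\Q$ and $S_0=\emptyset$. Lemma \ref{witness}, with $L=k$, gives characters $\chi_1$ and $\chi_2$ of orders $12$ and $35$. Starting from $M_1=M_2=k$, we enlarge two finite abelian extensions $M_1$, $M_2$ of $k$. We keep the list $(M_1,\chi_1),(M_2,\chi_2)$ admissible over $k$, and keep $B_{\chi_1}(M_1)=B_{\chi_2}(M_2)=0$.

First, we can make $M_ik_v$ contain any given finite abelian extension of $k_v$. For this, apply Proposition \ref{local} with $d=1$, $L=M_i$, and the list consisting of $(k,\chi_i)$.

Second, we can make $M_1M_2$ contain $k_\eta$ for any given $\eta:G_k\to\Z/\ell^n$. Since $k_\eta/k$ is an $\ell$-extension, the list $(M_1,\chi_1),(M_2k_\eta,\chi_2)$ is $\ell$-admissible over $k$. Apply Proposition \ref{step} to it with $L=F=k$ and $\Psi_0=0$, taking $S$ to contain the bad primes of $B$ and the primes ramified in $M_1M_2k_\eta k_{\chi_1}k_{\chi_2}$. Put
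$$
M_1':=M_1k_\Psi,\qquad M_2':=M_2k_{\Psi+\eta},
$$
so that $k_\eta\subset M_1'M_2'$. Both $k_\Psi$ and $k_{\Psi+\eta}$ are totally ramified at $r_1$ and $r_2$. Hence $M_2'\cap M_2k_\eta=M_2$, and the new list is admissible as in the proof of Proposition \ref{step}(iv). By Proposition \ref{step}(iii) we have $B_{\chi_1}(M_1')=0$ and
$$
B_{\chi_2}(M_2')\subset B_{\chi_2}(M_2k_\eta k_\Psi)=B_{\chi_2}(M_2k_\eta).
$$
Thus $B_{\chi_2}(M_2')=B_{\chi_2}(M_2)=0$.

There are countably many tasks of these two kinds. Carry them all out, and let $K_i$ be the union of the successive fields $M_i$. Then $K_1K_2=\Q^\ab$, $K_i\Q_v=\Q_v^\ab$ for every $v$, and $B_{\chi_i}(K_i)=0$.
\end{proof}

\section{Additional remarks}

\begin{rem}
Let $K$ be as in Theorem \ref{main}. Every finite extension of $K$ has trivial Brauer group, so $G_K$ is projective \cite[\S II.3]{serre}. Every Henselization of $K$ at a nontrivial valuation is algebraically closed. Pseudo algebraically closed fields of characteristic zero have both of these properties \cite[Chapter 11]{FJ}, but they are large, so $K$ is not one of them. Geyer and Jarden \cite{GJ} constructed fields that are not pseudo algebraically closed and have separably closed Henselizations, by repeatedly adjoining generic points of varieties. Our examples are algebraic and Galois over $\Q$.

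Similarly, for a finite set $S_0$, the maximal extension of $\Q$ in which $S_0$ splits completely is large \cite{pop}. By Theorem \ref{precise} it has a Galois subfield with the same completions that is not large. This applies in particular to the field of all totally real numbers.
\end{rem}

\begin{rem}
The twist by $\chi$ supplies silent primes for every $\ell$. Through the condition $c\ne c^{-1}$, it also keeps the relevant representations from being self-dual, so that no parity obstruction arises. The price is that our abelian varieties have dimension at least four. We do not know whether an elliptic curve over $\Q$ can have finite rank over a locally algebraically closed Galois extension.
\end{rem}

\begin{rem}
We have not decided whether $\Q^\ab$ or $\Q^{\mathrm{solv}}$ is large, nor proved the conjecture of \cite[\S5]{big} that the cyclotomic $\hat\Z$-extension of $\Q$ is not large. Our method needs the freedom to choose ramified primes, which a fixed field does not offer. What the theorems above show is that largeness of $\Q^\ab$ or $\Q^{\mathrm{solv}}$ cannot be deduced from their completions together with the fact that they are abelian or prosolvable over $\Q$.
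\end{rem}

\end{document}
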